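\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\h}{\mathfrak h}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Bir}{\operatorname{Bir}}

\begin{document}
\title[Algebraic Legendre transforms and Klein's conjecture]
{Algebraic Legendre transforms and Klein's conjecture on contact Cremona transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The birational contact transformations of the complex plane form a group $\G$ which contains the plane Cremona group and the Legendre involution. Klein conjectured that these generate $\G$. This article disproves the conjecture. We construct a homomorphism of $\G$ onto an infinite direct sum of copies of $\Z/2\Z$, which vanishes on Klein's generators and is non-zero on explicit involutions. Thus $\G$ is not perfect. It is generated neither by its connected algebraic subgroups nor by elements of bounded degree. The involutions are found by writing projective duality in a toric model, where it has a monomial form, and passing to a quotient of order three.
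\end{abstract}
\maketitle

\section{Introduction}

This article is concerned with generators for the group of birational contact transformations of the plane.

A line element of $\C^2$ is a point $(x,y)$ together with a slope $p$. By a \emph{contact Cremona transformation} we mean a birational map of the space $\C^3$ of line elements which multiplies the form
$$
\alpha:=dy-p\,dx
$$
by a rational function. Such a map acts on plane curves and respects their tangency. We write $\G$ for the group of all these maps.

Two kinds of elements of $\G$ are classical. Each element of the plane Cremona group $\Bir(\PP^2)$ acts on line elements through its differential, and is then called a \emph{point transformation}. The duality between points and lines gives the \emph{Legendre involution}
$$
\mathcal L:(x,y,p)\mapsto(p,\,xp-y,\,x).
$$
In his lectures on higher geometry, published in 1926, Klein \cite{Klein} conjectured that \emph{$\G$ is generated by the point transformations and $\mathcal L$}. This would be a contact counterpart of the Noether--Castelnuovo theorem. Gizatullin \cite{Giz} proved the corresponding statement for polynomial contact automorphisms of $\C^3$. Cerveau and D\'eserti \cite{CD} studied the birational group and recorded the conjecture as open. We know of no later solution.

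Where could further generators come from? Our construction has a parallel in work of Kobayashi, {\O}rsted and Pevzner \cite{KOP}. They analyse homogeneous functions on $\R^N$ by restricting the action of $GL(N,\R)$ to subgroups. In a non-standard model, in which an abelian subgroup is diagonalized, they find that the Knapp--Stein operator, a Fourier transform, turns into a substitution followed by a multiplication \cite[Theorem 6.1]{KOP}. Projective duality is the classical limit of the Fourier transform of homogeneous functions, and it takes a similar form, with the diagonal torus as the subgroup.

Let $(u_1:u_2:u_3)$ be coordinates on $\PP^2$, and let $h_i$ be the symbol of $u_i\partial/\partial u_i$, so that $h_1+h_2+h_3=0$. In these variables the duality reads $u_i\mapsto h_i/u_i$, $h_i\mapsto-h_i$. It now appears as the first member of a family of involutions
\begin{equation}\label{eqn:psiab}
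u_i\mapsto\frac{(ah_i+bh_{i+1})^a\,(ah_{i-1}+bh_i)^b}{u_i},
\qquad h_i\mapsto-h_i\qquad(i\in\Z/3\Z),
\end{equation}
indexed by pairs of coprime integers $(a,b)$. They all commute with the cyclic permutation $\sigma$ of the indices. The surface $\PP^2/\langle\sigma\rangle$ is rational, and we fix a birational identification of it with the plane. Then \eqref{eqn:psiab} defines an involution $\psi_{a,b}\in\G$.

The following is proved in Theorems \ref{thm:chi}, \ref{thm:Klein} and \ref{thm:bounded}.

\begin{thm}\label{thm:main}
There are an infinite set $\mathcal N$ of positive integers and a surjective homomorphism
$$
\chi:\G\longrightarrow\bigoplus_{N\in\mathcal N}(\Z/2\Z)\,[N]
$$
with the following properties.
\begin{enumerate}
\item[1)] For all but finitely many coprime pairs $(a,b)$,
$$
\chi(\psi_{a,b})=[a^2-ab+b^2].
$$
\item[2)] The kernel of $\chi$ contains all point transformations, the Legendre involution, and every connected algebraic subgroup of $\G$.
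\item[3)] For each $d$, the elements of degree at most $d$ generate a subgroup of $\G$ whose image under $\chi$ is finite.
\end{enumerate}
In particular, Klein's conjecture is false.
\end{thm}

Here the degree is that of a birational map of $\PP^3\supset\C^3$. By 3), the conjecture cannot be repaired by adding generators of bounded degree. The theorem also shows that $\G$ is neither perfect nor simple, and that it has uncountably many subgroups of index two.

The proof uses valuations along which the symplectic form stays regular (Sections \ref{sec:val} and \ref{sec:local}), the toric model of the Legendre transform (Section \ref{sec:model}), and Newton polygons of linear systems (Section \ref{sec:systems}). Its central step is an inequality of Noether--Fano type which compares two toric models (Theorem \ref{thm:key}). No result of \cite{KOP} is needed, and we do not use the minimal model program.

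\medskip
\textbf{Notation:} All varieties are over $\C$. For finite dimensional subspaces $V,V'$ of a field, $VV'$ is the span of the products of their elements, and $V^k$ is the $k$-fold product. For a valuation $v$, we put $v(V):=\min\{v(f):0\ne f\in V\}$. Thus $v(VV')=v(V)+v(V')$.

\section{Symplectic valuations}\label{sec:val}

Let $F:=\C(x,y,\xi,\eta)$ be the function field of $T^*\C^2$. It carries the Liouville form $\theta=\xi\,dx+\eta\,dy$, the symplectic form $\omega=d\theta$, and the Poisson bracket with $\{\xi,x\}=\{\eta,y\}=1$. With $p=-\xi/\eta$ we have $\theta=\eta\alpha$. The kernel of the Euler derivation $\xi\partial_\xi+\eta\partial_\eta$ is
$$
F_0:=\C(x,y,p).
$$

An automorphism of $F_0$ which multiplies $\alpha$ by $f$ extends to an automorphism of $(F,\theta)$ by $\eta\mapsto\eta/f$. Conversely, the Euler derivation is the vector field whose contraction with $\omega$ is $\theta$. Hence every automorphism of $(F,\theta)$ preserves $F_0$ and arises in this way. Letting maps act on functions by $f\mapsto f\circ g^{-1}$, we identify
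$$
\G=\operatorname{Aut}_\C(F,\theta).
$$

\begin{defn}
A valuation $v:F^\times\to\Z$ is \emph{symplectic} if it is the order along a prime divisor of a smooth variety with function field $F$ on which $\theta$ is regular and $\omega$ is non-degenerate. We denote by $\D$ the set of these valuations.
\end{defn}

The variety need not be complete. The set $\D$ depends only on $(F,\theta)$, so it is stable under $\G$. When we extend $v\in\D$ to a finite extension of $F$, we do not rescale it, and its values then lie in $\Q$. If the extension is unramified, then $\theta$ is regular and $\omega$ is non-degenerate at the generic point of the divisor upstairs as well.

\begin{lem}\label{lem:bracket}
Let $v\in\D$ be extended to a finite extension $K$ of $F$.
\begin{enumerate}
\item[1)] We have $v(\{f,g\})\ge v(f)+v(g)-1$ for all $f,g\in K^\times$.
\item[2)] If $\omega=\sum_i df_i\wedge d\log g_i$ with $f_i,g_i\in K^\times$, then $v(f_i)\le0$ for some $i$.
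\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be the divisor defining $v$, and $t$ a local equation of $E$. Choose functions $y_1,y_2,y_3$, regular at the generic point of $E$, which restrict to a transcendence basis of $\C(E)$. Let $\widetilde E$ be the divisor of the normalization in $K$ which corresponds to the extension of $v$. At its generic point, the forms $dt/t,dy_1,dy_2,dy_3$ are a basis of the module of $1$-forms with at most a logarithmic pole. This module contains $d\log f$ for every $f\in K^\times$.

1) The brackets $\{t,y_i\}$ and $\{y_i,y_j\}$ are regular, and $\{t,t\}=0$. Hence $v(\{f,g\}/fg)\ge-1$.

2) Suppose that $v(f_i)>0$ for all $i$, and let $t'$ be a local equation of $\widetilde E$. Then $\omega=\sum f_i\,d\log f_i\wedge d\log g_i$ has the form $dt'\wedge\eta_1+t'\eta_2$ with $\eta_1,\eta_2$ regular. So $\omega$ restricts to zero on $\widetilde E$. As $\widetilde E\to E$ is generically \'etale, it restricts to zero on $E$. This is impossible for a hypersurface in a symplectic fourfold.
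\end{proof}

\section{Algebraic Legendre transform in a toric model}\label{sec:model}

Let $T\subset\PP^2$ be the torus $u_1u_2u_3\ne0$. Its lattices of cocharacters and characters are
$$
\Lambda:=\Z^3/\Z(1,1,1),\qquad
\Lambda^*:=\{m\in\Z^3:m_1+m_2+m_3=0\}.
$$
We write $e_1,e_2,e_3\in\Lambda$ for the images of the standard basis, and $u^m$ for the character attached to $m$. We have $T^*T=T\times\h$, where $\h:=\{h\in\C^3:\sum h_i=0\}$. Put
$$
A:=\C[T\times\h],\qquad K:=\operatorname{Frac}A,\qquad
\theta=\sum_i h_i\,d\log u_i .
$$
The ring $A$ is factorial, and its units are the constant multiples of the $u^m$. Each $\ell\in\Lambda$ defines a linear form $h_\ell:=\sum\ell_ih_i$ on $\h$, and
\begin{equation}\label{eqn:hu}
\{h_\ell,u^m\}=\langle\ell,m\rangle u^m,\qquad
\{h_\ell,h_{\ell'}\}=\{u^m,u^{m'}\}=0.
\end{equation}

The cyclic permutation acts by $\sigma e_i=e_{i+1}$, $\sigma h_\ell=h_{\sigma\ell}$ and $\sigma u^m=u^{\sigma m}$. It preserves $\theta$, and $1+\sigma+\sigma^2=0$ on both lattices. It is a rotation for the Euclidean norm
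$$
|ae_1+be_2|^2:=a^2-ab+b^2 .
$$
The action on $T\times\h$ is free off the surface $h=0$. Consequently, the invariant field $K^\sigma$, with the form $\theta$, is the function field of the cotangent bundle of the smooth part of $T/\langle\sigma\rangle$. This surface is rational, as one sees by diagonalizing $\sigma$ on $\PP^2$.

\begin{defn}
A \emph{toric model} is an isomorphism $(F,\theta)\simeq(K^\sigma,\theta)$. Its \emph{base} is the subfield $B\subset F$ corresponding to $\C(\h)^\sigma$. We denote by $\mathcal B$ the set of all bases of toric models.
\end{defn}

The group $\G$ acts on the set of toric models and on $\mathcal B$. The identification chosen in the Introduction is a toric model. We call it the \emph{reference model}, and denote its base by $B_0$.

For $\ell\in\Lambda\setminus\{0\}$, we define a substitution $\psi_\ell$ by
\begin{equation}\label{eqn:psi}
\psi_\ell(h_i):=-h_i,\qquad
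\psi_\ell(u^m):=u^{-m}\prod_{k=0}^2(h_{\sigma^k\ell})^{\langle\sigma^k\ell,m\rangle}.
\end{equation}
For $\ell=ae_1+be_2$ this is \eqref{eqn:psiab}.

\begin{prop}[algebraic Legendre transform]\label{prop:psi}
The substitution $\psi_\ell$ is an involution of $K$ which commutes with $\sigma$ and preserves $\theta$. Through the reference model it defines an element of $\G$.
\end{prop}

\begin{proof}
The three exponents in \eqref{eqn:psi} add up to zero. Hence the product is unchanged by $h\mapsto-h$, and $\psi_\ell^2=1$. The formula is visibly $\sigma$-equivariant. Finally,
$$
\psi_\ell\theta=\theta-\sum_kh_{\sigma^k\ell}\,d\log h_{\sigma^k\ell}
=\theta-d\Bigl(\sum_kh_{\sigma^k\ell}\Bigr)=\theta .\qedhere
$$
\end{proof}

\begin{rem}
The map $\psi_{e_1}$ is projective duality. The isogeny $T\to T$ defined by $e_i\mapsto\sigma^{i-1}\ell$ carries $\psi_{e_1}$ to $\psi_\ell$. So our element of $\G$ is the duality between the quotients of the plane and of its dual by a group of order $3|\ell|^2$. Products of powers of linear forms as in \eqref{eqn:psi} are familiar from the Horn--Kapranov uniformization \cite{Kap}.
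\end{rem}

Let $h_\pm$ be non-zero linear forms on which $\sigma$ acts by $e^{\pm2\pi i/3}$. In a toric model with base $B$, we set
$$
z:=h_+^3/h_-^3,\qquad\text{so that}\qquad B\cap F_0=\C(z).
$$
We next show that $z$ determines the base, and that the base nearly determines the model.

\begin{lem}\label{lem:models}
Let $(u,h)$ and $(u',h')$ be the variables of two toric models, with bases $B$ and $B'$.
\begin{enumerate}
\item[1)] If $z\in B'$, then $B=B'$.
\item[2)] If $B=B'$, then the two cubic extensions of $F$ may be identified. After a relabelling by an isometry of $\Lambda$, we have
$$
h'_\ell=h_\ell,\qquad u'^m=c_m\,u^m\quad\text{with }c_m\in\C(\h)^\times .
$$
For each primitive $\ell\in\Lambda$ there is an integer $j_0$ such that $\ord_{h_\ell}c_m=j_0\langle\ell,m\rangle$ for all $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\overline B\supset\C(\h)$ be an algebraic closure of $B$. Then $F\otimes_B\overline B$ is the field $\overline B(T)$. The bracket and the Euler derivation extend to it uniquely. The derivation $\partial:=\{z,\cdot\}$ is $\overline B$-linear, and it multiplies $u^m$ by the derivative of $z$ in the direction $m$. These eigenvalues are distinct, because a non-constant homogeneous function of degree zero on a plane is not invariant under translation in any direction.

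We claim that the eigenvectors of $\partial$ in $\overline B(T)$ are the monomials $cu^m$ with $c\in\overline B{}^\times$. Indeed, let $P/Q$ be an eigenvector, where $P,Q$ are coprime Laurent polynomials. Then $Q$ divides $\partial Q$. The support of $\partial Q$ lies in that of $Q$, so $\partial Q\in\overline BQ$, and $Q$ is a monomial. The same applies to $P$.

1) By the claim, $B$ is the kernel of $\partial$ in $F$. If $z\in B'$, then $z$ is a non-constant homogeneous function of degree zero in $h'$. The same argument shows that this kernel is $B'$.

2) We embed $\C(h')$ in $\overline B$, and apply the claim to both models. After a relabelling by an element of $GL(\Lambda)$, we get $u'^m=c_mu^m$ with $c_m\in\overline B{}^\times$. By \eqref{eqn:hu}, the element $h'_\ell-h_\ell$ Poisson commutes with $\overline B(T)$, so it is constant. It is homogeneous of degree one, hence zero. Therefore both cubic extensions equal $F\cdot\C(\h)$, and $c_m\in\C(\h)$. The relabelling normalizes their Galois group $\langle\sigma\rangle$, and is thus an isometry.

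Define $\nu\in\Lambda$ by $\ord_{h_\ell}c_m=\langle\nu,m\rangle$. The two expressions for $\theta$ differ by a logarithmic form on $\h$, whose residue along the line $h_\ell=0$ is $h_\nu$. This form is zero. So $h_\nu$ vanishes on the line, which means that $\nu\in\Z\ell$.
\end{proof}

\section{Linear systems in a toric model}\label{sec:systems}

We fix a toric model with base $B$. An element $P\in A$ is written as $P=\sum_mP_m(h)u^m$.

Let $V\ne0$ be a finite dimensional subspace of $F_0$. There is $\Phi\in K^\times$ such that
$$
V^\flat:=\Phi V
$$
lies in $A$ and has no common factor. This \emph{reduced form} is unique up to a unit of $A$, and its elements are homogeneous in $h$ of one and the same degree. A product of reduced forms is reduced. The \emph{support} $S$ of $V^\flat$ is the set of $m$ such that $P_m\ne0$ for some $P\in V^\flat$. We define the \emph{widths}
$$
w_\ell(V):=\max_{m\in S}\langle\ell,m\rangle-\min_{m\in S}\langle\ell,m\rangle,
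\qquad w(V):=w_{e_1}(V).
$$
They are additive under products of subspaces.

For the cube $V^3$ we may use the multiplier $\Phi\,\sigma(\Phi)\,\sigma^2(\Phi)\in F$. We always do so, and then $(V^3)^\flat$ consists of $\sigma$-invariant polynomials. It is unique, since $\sigma$-invariant units are constant, and its support is $\sigma$-stable. In particular, $w(V)=0$ only if this support is $\{0\}$, in which case the ratios of elements of $V$ lie in $B$.

\begin{defn}
A \emph{system} is a subspace $W=V^3$, where $V\subset F_0$ is finite dimensional, contains $1$, and generates the field $F_0$.
\end{defn}

Products of systems are systems, and $\G$ acts on them. For a system $W$ we have
\begin{equation}\label{eqn:width}
w(W)\ge1,\qquad w_\ell(W)\ge\tfrac34\,|\ell|\,w(W).
\end{equation}
The first inequality holds since $F_0\not\subset B$. For the second, let $\rho$ be the largest dual norm of a point of the support. Then $w(W)\le2\rho$. The orbit of such a point is an equilateral triangle, whose width in every direction is at least $3\rho/2$.

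For a non-zero linear form $\lambda$ on $\h$ and $\nu\in\Lambda\otimes\R$, put
\begin{equation}\label{eqn:f}
f_\lambda(\nu):=\min\{\ord_\lambda P_m+\langle\nu,m\rangle:\ P\in W^\flat,\ P_m\ne0\}.
\end{equation}
This is a concave piecewise linear function of $\nu$. It is the value on $W^\flat$ of a monomial valuation, so it is additive in $W$. For primitive $\ell\in\Lambda$ and $j\in\Z$, set
$$
\kappa_{\ell,j}(W):=2f_{h_\ell}(j\ell)-f_{h_\ell}((j-1)\ell)-f_{h_\ell}((j+1)\ell).
$$
These numbers are non-negative and additive in $W$. Their sum is the total change of slope:
$$
\sum_{j\in\Z}\kappa_{\ell,j}(W)=w_\ell(W).
$$

\begin{defn}
The \emph{dispersion} of $W$ at $\ell$ is
$$
\Delta_\ell(W):=w_\ell(W)-\max_j\kappa_{\ell,j}(W).
$$
If $\Delta_\ell(W)<\frac12w_\ell(W)$, there is a unique $j$ with $\kappa_{\ell,j}(W)>\frac12w_\ell(W)$. We call it the \emph{position} of $W$ at $\ell$, and denote it by $j_\ell(W)$.
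\end{defn}

By symmetry, $j_{\sigma\ell}=j_\ell$ and $j_{-\ell}=-j_\ell$.

\begin{lem}\label{lem:indep}
If the model is replaced by another one with the same base, then, up to a relabelling of $\Lambda$ by an isometry, the widths and dispersions are unchanged. The position $j_\ell(W)$ changes by an integer independent of $W$.
\end{lem}

\begin{proof}
We use Lemma \ref{lem:models} 2). The two reduced forms of $W$ differ by a $\sigma$-invariant unit of $\C(\h)[T]$, that is, by an element of $B$. So they have the same support. The function $j\mapsto f_{h_\ell}(j\ell)$ is translated by $j_0$ and changed by an additive constant.
\end{proof}

Isometries permute the six vectors $\pm e_i$, which all give the same width. So $w$ depends only on $B$, and we write $w_B$. Likewise we write $\Delta_{B,\ell}$ and $j_{B,\ell}$, a model having been chosen for each base.

\section{Symplectic valuations in a toric model}\label{sec:local}

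We keep a fixed toric model. We first show that $\D$ is large enough to detect the width.

\begin{lem}\label{lem:mono}
Let $V,V'\subset F_0$ be non-zero finite dimensional subspaces, and $f\in F^\times$. If $v(fV)\ge v(V')$ for all $v\in\D$, then $w(V)\le w(V')$.
\end{lem}

\begin{proof}
There is $q\in K^\times$ such that
\begin{equation}\label{eqn:q}
v(qV^\flat)\ge v(V'^\flat)
\end{equation}
for every extension $v$ to $K$ of an element of $\D$. Since $\sigma$ acts freely in codimension one, the order along any prime divisor of $T\times\h$ is such an extension. Hence $q\in A$.

The automorphism $h_i\mapsto h_i$, $u^m\mapsto u^m\prod_ih_i^{m_i}$ of $K$ commutes with $\sigma$ and preserves $\theta$. Composing $\ord_{h_1}$ with its $j$-th power, we see that \eqref{eqn:q} holds for the valuations
$$
P\mapsto\min_m(\ord_{h_1}P_m+jm_1),\qquad j\in\Z .
$$
Letting $j\to\pm\infty$, we find that the interval spanned by $m_1$ on the support of $qV^\flat$ lies in the corresponding interval for $V'^\flat$. Multiplication by $q$ does not shorten this interval, and the lemma follows.
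\end{proof}

In the other direction, we need restrictions on an arbitrary $v\in\D$. Extend it to $K$, with values in $\frac13\Z$. Define $\delta\in\frac13\Z$ and $\nu\in\frac13\Lambda$ by
$$
\delta:=-\min\{v(\lambda):\lambda\ne0\text{ a linear form on }\h\},
\qquad v(u^m)=\langle\nu,m\rangle .
$$
Up to a scalar, there is at most one non-zero linear form $\lambda_v$ with $v(\lambda_v)>-\delta$. We put $\varepsilon:=v(\lambda_v)+\delta$ if it exists, and $\varepsilon:=0$ otherwise. Binary forms are products of linear forms. Thus, for any homogeneous $Q\in\C[\h]$,
\begin{equation}\label{eqn:vQ}
v(Q)=-\delta\deg Q+\varepsilon\ord_{\lambda_v}Q ,
\end{equation}
where the last term is omitted if $\varepsilon=0$.

\begin{prop}\label{prop:local}
\
\begin{enumerate}
\item[1)] Either $\delta=0$ or $\delta\ge\frac13$.
\item[2)] Suppose that $\lambda_v=h_\ell$ with $\ell\in\Lambda$ primitive. If $\delta>0$, then $\varepsilon\le2\delta$. If $\delta=0$, then $\varepsilon=1$ and $\nu\in\Z\ell$.
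\item[3)] For any system $W$, any $P\in W^\flat$ and any $m$,
$$
v(P_mu^m)\ge v(W^\flat)-8\delta\,w(W).
$$
\end{enumerate}
\end{prop}

\begin{proof}
1) We have $\omega=\sum_{i=1}^2dh_i\wedge d\log(u_i/u_3)$. So $\delta\ge0$ by Lemma \ref{lem:bracket} 2).

Before going on, consider the case where $v$ is ramified in $K/F$. Then $\sigma$ preserves $v$ and acts trivially on the residue field. Hence an eigenvector of $\sigma$ with eigenvalue different from $1$ cannot have its valuation in $\Z=v(F^\times)$. We apply this to $h_+$, $h_-$ and $h_+/h_-$, and find that $\delta\ne0$ and that $\lambda_v$ is $h_+$ or $h_-$. It follows that $v$ is unramified whenever $\delta=0$ or $\lambda_v=h_\ell$.

2) Here $v$ is unramified, so $\delta$ and $\varepsilon$ are integers and $\nu\in\Lambda$. By \eqref{eqn:hu} and Lemma \ref{lem:bracket} 1), we have $v(h_\ell)\le1$. That is, $\varepsilon\le1+\delta$. This gives $\varepsilon\le2\delta$ if $\delta>0$, and $\varepsilon=1$ if $\delta=0$. In the latter case the $h_i$ are regular along the divisor, and the residue of $\theta$ is the restriction of $h_\nu$. As $\theta$ is regular, $h_\nu$ is a multiple of $\lambda_v$. Hence $\nu\in\Z\ell$.

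3) Put $w=w(W)$. We can transform $P$ into a non-zero multiple of $P_mu^m$ by applying $2w$ operators of the form $\{h_i,\cdot\}-c$. Namely, for $i=1,2$, we let $c$ run over the integers other than $m_i$ in the interval spanned by the $i$-th coordinate on the support. By Lemma \ref{lem:bracket} 1), each operator lowers $v$ by at most $1+\delta$. If $\delta>0$, then $1+\delta\le4\delta$, and we are done.

Suppose that $\delta=0$. Then $v$ is unramified, and the vector fields $\{h_i,\cdot\}$ are regular along the divisor. If they are tangent to it, the operators above do not lower $v$, and we are done again.

Otherwise one of these fields, say $\partial$, is transversal. Then $v(\partial f)=v(f)-1$ whenever $v(f)\ne0$. By \eqref{eqn:hu}, it follows that $v$ vanishes on the $u^m$ and on $\C(\h)^\times$. The birational map to $T\times\h$ is therefore regular at the generic point of the divisor. It is \'etale there, because it preserves the non-vanishing form $\omega^2$. Thus $v$ is the order along a prime divisor of $T\times\h$. We get $v(W^\flat)=0$, while $v(P_mu^m)\ge0$.
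\end{proof}

\section{Comparison of two toric models}\label{sec:key}

We now prove that a system whose dispersion is large compared with its width must be wide for every other base.

\begin{thm}\label{thm:key}
Let $B\ne B'$ be two bases. For every system $W$ and every primitive $\ell\in\Lambda$,
$$
\Delta_{B,\ell}(W)\le48\,w_B(W)+18\,w_{B'}(W).
$$
\end{thm}

The rest of this section gives the proof. We work in the model with base $B$, and write $w=w_B(W)$. Let $W^\flat=\Phi W$ with $\Phi\in F$, and let $n$ be the degree of $W^\flat$ in $h$.

The origin lies in the convex hull of the support. So each function $f_\lambda$ of \eqref{eqn:f} is bounded above, and attains a rational maximum $\bar f_\lambda$. We have $\bar f_{\sigma\lambda}=\bar f_\lambda$. For all but finitely many lines $\C\lambda$, we have $f_\lambda(\nu)=\min_{m\in S}\langle\nu,m\rangle$ and $\bar f_\lambda=0$. Below, sums and products over $\lambda$ take one form from each line. Put
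$$
s:=n-\sum_\lambda\bar f_\lambda,\qquad
\gamma:=\bar f_{h_\ell}-\max_{j\in\Z}f_{h_\ell}(j\ell)\ \ge0 .
$$

\begin{lem}\label{lem:disp}
We have $s\ge0$ and $\Delta_{B,\ell}(W)\le6(s+\gamma)$.
\end{lem}

\begin{proof}
Take $P\in W^\flat$ and $m$ with $P_m\ne0$. Since $P$ is $\sigma$-invariant,
$$
Q:=P_m\,P_{\sigma m}\,P_{\sigma^2m}
$$
is a non-zero binary form of degree $3n$. From $m+\sigma m+\sigma^2m=0$ we get $\ord_\lambda Q\ge3\bar f_\lambda$ for every $\lambda$. Since $\sum_\lambda\ord_\lambda Q=3n$, it follows that $s\ge0$ and
$$
\ord_{h_\ell}Q\le3(s+\bar f_{h_\ell}).
$$

Write $f(j):=f_{h_\ell}(j\ell)$, and let $j$ be an integer at which $f$ is maximal on $\Z$. The three numbers
$$
\ord_{h_\ell}P_{\sigma^km}+j\langle\ell,\sigma^km\rangle-f(j)\qquad(k=0,1,2)
$$
are non-negative. Their sum is $\ord_{h_\ell}Q-3f(j)\le3(s+\gamma)$. So the first one is at most $3(s+\gamma)$, and
$$
f(j\pm1)\le f(j)+3(s+\gamma)\pm\langle\ell,m\rangle .
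$$
This holds for every $m$ in the support. Choosing the best $m$ for each sign, we obtain $\kappa_{\ell,j}(W)\ge w_\ell(W)-6(s+\gamma)$.
\end{proof}

Let $Z:=\C+\C z\subset F_0$ be the pencil defined by $z=h_+^3/h_-^3$.

\begin{lem}\label{lem:pencil}
Suppose that $s+\gamma>8w$. Then there are $f\in F^\times$ and positive integers $k,q$ with $3q=k(s+\gamma-8w)$ such that
$$
v(fZ^q)\ge v(W^k)\qquad\text{for all }v\in\D .
$$
\end{lem}

\begin{proof}
We call $\lambda$ \emph{special} if it lies on one of the three distinct lines $\C h_{\sigma^i\ell}$. Put $r_\lambda:=\bar f_\lambda-\gamma$ if $\lambda$ is special, and $r_\lambda:=\bar f_\lambda$ otherwise. Consider the formal product with rational exponents
$$
R:=\prod_\lambda\lambda^{r_\lambda},\qquad\deg R=n-s-3\gamma .
$$
Extend $v\in\D$ to $K$, and use the notation of Section \ref{sec:local}. Let $v_*$ be the minimum of $v(P_mu^m)$ over all $P\in W^\flat$ and all $m$. We claim that
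\begin{equation}\label{eqn:R}
v(R)-v_*\ge\delta(s+\gamma).
\end{equation}

If $\varepsilon=0$, then \eqref{eqn:vQ} gives $v(R)=-\delta\deg R$ and
$$
v_*=-\delta n+\min_{m\in S}\langle\nu,m\rangle\le-\delta n .
$$
So the claim holds. If $\varepsilon>0$, then \eqref{eqn:vQ} gives, with $\lambda=\lambda_v$,
$$
v(R)-v_*=\delta(s+3\gamma)+\varepsilon\bigl(r_\lambda-f_\lambda(\nu/\varepsilon)\bigr).
$$
It suffices to show that the last term is at least $-2\delta\gamma$. There are three cases.
\begin{itemize}
\item[--] If $\lambda$ is not special, the term is non-negative.
\item[--] If $\lambda$ is special and $\delta>0$, it is at least $-\varepsilon\gamma$, and $\varepsilon\le2\delta$ by Proposition \ref{prop:local} 2).
\item[--] If $\lambda=h_{\sigma^i\ell}$ and $\delta=0$, then $\nu/\varepsilon\in\Z\sigma^i\ell$ by Proposition \ref{prop:local} 2). The term is non-negative, since $r_\lambda$ is the maximum of $f_\lambda$ on $\Z\sigma^i\ell$.
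\end{itemize}
This proves \eqref{eqn:R}. Together with Proposition \ref{prop:local} 3), it yields
\begin{equation}\label{eqn:R2}
v(R)-\delta(s+\gamma-8w)\ge v(\Phi)+v(W).
\end{equation}

As $r_{\sigma\lambda}=r_\lambda$, we can choose $k>0$ such that $R^k\in F$ and such that $q:=k(s+\gamma-8w)/3$ is an integer. The space $h_-^3Z$ is spanned by $h_+^3,h_-^3\in F$, so $v(h_-^3Z)=-3\delta$. Multiplying \eqref{eqn:R2} by $k$, we get the assertion with $f:=R^k\Phi^{-k}h_-^{3q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
By Lemma \ref{lem:disp}, it is enough to prove
$$
s+\gamma\le8w+3w_{B'}(W).
$$
We may assume that $s+\gamma>8w$. We apply Lemma \ref{lem:mono}, in a model with base $B'$, to the conclusion of Lemma \ref{lem:pencil}. This gives $q\,w_{B'}(Z)\le k\,w_{B'}(W)$. By Lemma \ref{lem:models} 1) we have $z\notin B'$, so $w_{B'}(Z)\ge1$. Hence $s+\gamma-8w=3q/k\le3w_{B'}(W)$.
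\end{proof}

\section{Characters of the contact Cremona group}\label{sec:chi}

The plan is to attach positions to each system of contact coordinates, and to count modulo two how far they move under an element of $\G$.

Let
$$
W_0:=(\C+\C x+\C y+\C p)^3,\qquad w_0:=w_{B_0}(W_0).
$$
In the reference model, for each $m$ in the support of $W_0^\flat$, choose $P\in W_0^\flat$ with $P_m\ne0$. Only finitely many lines of linear forms divide one of these coefficients. We fix a number
$$
L>528\,w_0
$$
such that $h_\ell$ divides none of them if $\ell$ is primitive and $|\ell|\ge L$. We call such vectors $\ell$ \emph{long}. The set $\mathcal N$ of the values $|\ell|^2$ for long $\ell$ is infinite. In the reference model we have, for $W_0$ and any long $\ell$,
\begin{equation}\label{eqn:f0}
f_{h_\ell}(\nu)=\min_{m\in S}\langle\nu,m\rangle,
\qquad\text{and hence}\qquad j_{B_0,\ell}(W_0)=0 .
\end{equation}

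\begin{lem}\label{lem:pos}
The position $j_{B,\ell}(gW_0)$ exists for all $g\in\G$, all $B\in\mathcal B$ and all long $\ell$.
\end{lem}

\begin{proof}
Transporting the model by $g^{-1}$, we may assume that $g=1$. For $B=B_0$ we use \eqref{eqn:f0}. For $B\ne B_0$, Theorem \ref{thm:key} gives
$$
\Delta_{B,\ell}(W_0)\le48\,w_B(W_0)+18\,w_0\le66\,w_0\,w_B(W_0)<\tfrac38|\ell|\,w_B(W_0).
$$
By \eqref{eqn:width}, the right-hand side is at most $\frac12w_\ell(W_0)$.
\end{proof}

Let $W_1,W_2$ belong to the orbit $\G W_0$. We say that a pair $(B,\ell)$, with $\ell$ long, \emph{separates} them if $j_{B,\ell}(W_1)\ne j_{B,\ell}(W_2)$.

\begin{prop}\label{prop:sep}
Let $W_1,W_2\in\G W_0$.
\begin{enumerate}
\item[1)] If $(B,\ell)$ separates $W_1$ and $W_2$, then for every base $B'\ne B$,
$$
|\ell|\le256+48\bigl(w_{B'}(W_1)+w_{B'}(W_2)\bigr).
$$
\item[2)] Only finitely many pairs $(B,\ell)$ separate $W_1$ and $W_2$.
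\end{enumerate}
\end{prop}

\begin{proof}
Let $(B,\ell)$ be a separating pair, and put $W:=W_1^{k_1}W_2^{k_2}$ with $k_1,k_2\ge1$. Any integer $j$ differs from the position of one of the $W_i$. By additivity, that position contributes more than $\frac12k_iw_\ell(W_i)$ to $\sum_{j'\ne j}\kappa_{\ell,j'}(W)$. So \eqref{eqn:width} gives
\begin{equation}\label{eqn:mix}
\Delta_{B,\ell}(W)\ge\tfrac38|\ell|\min\{k_1w_B(W_1),\,k_2w_B(W_2)\}.
\end{equation}

1) Take $k_1=w_B(W_2)$ and $k_2=w_B(W_1)$. By \eqref{eqn:mix} and Theorem \ref{thm:key},
$$
\tfrac38|\ell|\,k_1k_2\le96\,k_1k_2+18\bigl(k_1w_{B'}(W_1)+k_2w_{B'}(W_2)\bigr).
$$
We divide by $\frac38k_1k_2$.

2) For a fixed base, both positions are $0$ for all but finitely many $\ell$, for the same reason as in \eqref{eqn:f0}. It remains to show that only finitely many bases occur.

Each $W_i$ contains $1$ and generates $F_0$. So there are $f_1,f_2\in F_0^\times$ and $d\ge1$ such that $f_1W_1\subset W_2^d$ and $f_2W_2\subset W_1^d$. By Lemma \ref{lem:mono}, the ratio
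$$
\rho_B:=w_B(W_2)/w_B(W_1)
$$
lies in $[1/d,d]$ for every base $B$. If infinitely many bases occurred, we could find separating pairs $(B,\ell)$ and $(B',\ell')$ with $B\ne B'$ and $\rho_B\le\rho_{B'}\le2\rho_B$.

Choose $k_1/k_2=\rho_B$. For each of the two bases, the minimum in \eqref{eqn:mix} is then at least one third of the width of $W$. Applying Theorem \ref{thm:key} in both directions, we get
$$
\tfrac L8\bigl(w_B(W)+w_{B'}(W)\bigr)\le\Delta_{B,\ell}(W)+\Delta_{B',\ell'}(W)
\le66\bigl(w_B(W)+w_{B'}(W)\bigr).
$$
This contradicts $L>528$.
\end{proof}

For $W_1,W_2\in\G W_0$ we can now form the finite sum
$$
c(W_1,W_2):=\sum_{B\in\mathcal B}\ \sum_{\ell}
\bigl(j_{B,\ell}(W_2)-j_{B,\ell}(W_1)\bigr)\,\bigl[\,|\ell|^2\bigr]
\ \in\bigoplus_{N\in\mathcal N}(\Z/2\Z)[N].
$$
Here $\ell$ runs over the long vectors modulo the group $\{\pm1,\pm\sigma,\pm\sigma^2\}$. The choice of representatives is immaterial, since we count modulo two.

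\begin{thm}\label{thm:chi}
The map $\chi(g):=c(W_0,gW_0)$ is a homomorphism on $\G$. For every long $\ell$,
$$
\chi(\psi_\ell)=\bigl[\,|\ell|^2\bigr].
$$
In particular, $\chi$ is surjective.
\end{thm}

\begin{proof}
Clearly $c(W_1,W_3)=c(W_1,W_2)+c(W_2,W_3)$. By Lemma \ref{lem:indep}, the contribution of a base does not depend on the model chosen for it. As $\G$ permutes the toric models, we have $c(gW_1,gW_2)=c(W_1,W_2)$. Hence $\chi$ is a homomorphism.

Let $\ell$ be long. We determine the pairs $(B,\ell')$ which separate $W_0$ and $\psi_\ell W_0$. The involution $\psi_\ell$ preserves $B_0$, so $w_{B_0}(\psi_\ell W_0)=w_0$. If $B\ne B_0$, Proposition \ref{prop:sep} 1) would give $|\ell'|\le256+96w_0<L$. Thus only $B_0$ contributes.

By \eqref{eqn:psi}, the reduced form of $\psi_\ell W_0$ in the reference model consists, up to a common factor in $\C(\h)$, of the functions
$$
\sum_mP_m(-h)\prod_{k=0}^2(h_{\sigma^k\ell})^{\langle\sigma^k\ell,m\rangle}\,u^{-m},
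\qquad P\in W_0^\flat .
$$
Let $S$ be the support of $W_0^\flat$. By the choice of $L$, the function $f_{h_{\ell'}}(j\ell')$ attached to $\psi_\ell W_0$ equals, up to an additive constant,
$$
\begin{cases}
\min_{m\in S}\,(1-j)\langle\ell,m\rangle&\text{if }\ell'=\ell,\\
\min_{m\in S}\,(-j)\langle\ell',m\rangle&\text{if $\ell'$ is long and }\ell'\notin\{\pm\sigma^k\ell\}.
\end{cases}
$$
The position is $1$ in the first case and $0$ in the second. Comparing with \eqref{eqn:f0}, we obtain the formula for $\chi(\psi_\ell)$.
\end{proof}

All but finitely many primitive vectors are long, so this proves Theorem \ref{thm:main} 1). To locate Klein's generators, we recall a classical result.

\begin{fact}[Noether--Castelnuovo; see {\cite[Chapter 7]{Dol}}]\label{fact:NC}
The group $\Bir(\PP^2)$ is generated by $PGL(3,\C)$ and the involution $(x,y)\mapsto(1/x,1/y)$.
\end{fact}

\begin{thm}\label{thm:Klein}
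The kernel of $\chi$ contains every connected algebraic subgroup of $\G$, all point transformations, and $\mathcal L$. Consequently, for long $\ell$, the involution $\psi_\ell$ is not a product of point transformations and copies of $\mathcal L$.
\end{thm}

\begin{proof}
A connected Lie group is generated by squares, and $\chi$ vanishes on squares. This proves the first assertion. The involution in Fact \ref{fact:NC} belongs to $PGL(2,\C)\times PGL(2,\C)$, so $\chi$ vanishes on $\Bir(\PP^2)$.

In the Heisenberg coordinate $y':=y-\frac12xp$ we have $\alpha=dy'+\frac12(x\,dp-p\,dx)$. Thus $GL(2,\C)$ acts by contact transformations, linearly on $(x,p)$ and by the determinant on $y'$. The Legendre involution exchanges $x$ and $p$ and changes the sign of $y'$. It therefore lies in this connected group. The last assertion follows from Theorem \ref{thm:chi}.
\end{proof}

We compare the argument with earlier work. Estimating a linear system along all valuations, in order to restrict the possible models, is the Noether--Fano method, as used by Iskovskikh and Manin \cite{IM}. Homomorphisms onto sums of copies of $\Z/2\Z$ were constructed by Lamy and Zimmermann \cite{LZ} for plane Cremona groups over suitable non-closed fields, and by Blanc, Lamy and Zimmermann \cite{BLZ} for $\Bir(\PP^n)$ with $n\ge3$. They count Sarkisov links of a given type, and we have borrowed the idea of such a count. Here the objects counted are defined by the contact structure, and Theorem \ref{thm:key} takes the place of the description of relations between links. The formal pattern of Proposition \ref{prop:sep}, a family of projections of which only finitely many distinguish two given objects, resembles the projection axioms of Bestvina, Bromberg and Fujiwara \cite{BBF}.

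\section{Transformations of bounded degree}\label{sec:degree}

By a theorem of Hudson and Pan \cite{Pan}, the group $\Bir(\PP^3)$ is not generated by elements of bounded degree. We finish with the same statement for its subgroup $\G$.

\begin{thm}\label{thm:bounded}
For each $d$, there is a finite subgroup of $\bigoplus_N(\Z/2\Z)[N]$ which contains $\chi(g)$ for all $g\in\G$ of degree at most $d$. In particular, these elements do not generate $\G$.
\end{thm}

\begin{proof}
We first note that there is a base $B_1\ne B_0$. Otherwise $\G$ would preserve $B_0\cap F_0=\C(z)$, and we would get a homomorphism of abstract groups $PGL(3,\C)\to PGL(2,\C)$. The first group is simple and contains $(\Z/3\Z)^2$, while the second contains no such subgroup. So the homomorphism would be trivial, and $z$ would be invariant. But $PGL(3,\C)$ acts transitively on the line elements of $\PP^2$.

Put $w_1:=\max\{w_{B_0}(W_0),w_{B_1}(W_0)\}$, and let $g$ have degree at most $d$. The pull-backs of $x,y,p$ by $g$ are fractions with a common denominator $Q$, and their numerators and $Q$ have degree at most $d$. So $Q^3\,g^{-1}W_0\subset W_0^d$. By Lemma \ref{lem:mono},
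$$
w_{B_i}(g^{-1}W_0)\le d\,w_1\qquad(i=0,1).
$$
Suppose that $(B,\ell)$ separates $W_0$ and $g^{-1}W_0$. One of $B_0,B_1$ differs from $B$, and Proposition \ref{prop:sep} 1) gives
$$
|\ell|\le256+48(d+1)w_1 .
$$
Hence $\chi(g)=\chi(g^{-1})$ lies in the span of the finitely many $[N]$ for which $\sqrt N$ satisfies this bound. Since $\chi$ is onto an infinite group, the theorem follows.
\end{proof}

\end{document}
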